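\documentclass[twoside,12pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{bthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}
\newcommand{\zp}{\mathbb{Z}_p}
\newcommand{\qp}{\mathbb{Q}_p}
\newcommand{\fp}{\mathbb{F}_p}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\kl}{[\![}
\newcommand{\kr}{]\!]}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}
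\newcommand{\Tor}{\mathrm{Tor}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Iwasawa modules up to finite modules]{On the rank and the
structure of Iwasawa modules over a semisimple $p$-adic Lie group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact $p$-adic Lie group with simple Lie algebra. We
prove that almost every element of a finitely generated torsion
$\fp\kl G\kr$-module generates a submodule of finite index. Thus the
structure theorem for torsion modules holds with a single cyclic
module, and with a finite error in place of a pseudo-null one. This
is deduced from a rank inequality for semisimple groups, which extends
Harris' theorem on coinvariants to arbitrary finite dimensional
coefficient modules in characteristic $p$, with a power saving. We
also obtain a polynomial bound for the codimension of two-sided
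ideals, and we show, for $G$ torsion-free and pro-$p$, that a
$\zp\kl G\kr$-module with $r$ generators and $r+1$ random relations
is almost surely finite.
\end{abstract}

\maketitle

\section*{Introduction}

Class groups and Selmer groups over a $p$-adic Lie extension with
Galois group $G$ are studied as modules over the Iwasawa algebras
\[\La(G)=\zp\kl G\kr\quad\mbox{and}\quad\Om(G)=\fp\kl G\kr.\]
For $G=\zp$ a finitely generated torsion module is a direct sum of
cyclic modules up to a {\em finite} error. In higher dimension one
allows a {\em pseudo-null} error, that is, one of codimension at least
two. For non-commutative $G$ this notion is due to Venjakob
\cite{ven}, who proved that these rings are Auslander regular if $G$
has no $p$-torsion, and who described the $\zp$-torsion modules up to
pseudo-isomorphism. Coates, Schneider and Sujatha \cite{css} then
showed, for $p$-valued $G$, that every finitely generated torsion
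$\La(G)$-module is a direct sum of cyclic modules modulo pseudo-null
modules.

Such a theorem disregards much. Almost all of the possible dimensions
of a module are pseudo-null, and fine Selmer groups are conjectured to
be pseudo-null as well \cite{cs}. For $G=\zp^d$ the loss cannot be
avoided. The groups attached to motives without complex
multiplication are however far from commutative, and we ask:
\begin{quote}
If $G$ has simple Lie algebra, can torsion modules be described up to
{\em finite} modules?
\end{quote}
The following theorem gives such a description. Here ``almost every''
refers to Haar measure.

\begin{bthm} (Theorem \ref{structure})
Let $G$ be a compact $p$-adic Lie group with simple Lie algebra and
$M$ a finitely generated torsion $\Om(G)$-module. Then almost every
element of $M$ generates a submodule of finite index.
\end{bthm}

If $\Om=\Om(G)$ has no zero divisors, it follows that every left ideal
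is generated by two elements up to finite index, and that for every
$M$ as above there is a homomorphism
\[\Om/(\Om a+\Om b)\longrightarrow M\]
with finite kernel and cokernel. Over $\La(G)$, a torsion module with
$\mu=0$ is cyclic up to a finitely generated $\zp$-module. The model
for these statements is Stafford's work \cite{staff} on the Weyl
algebras in characteristic zero; see also \cite{amp}, where his
conjecture on torsion modules is proved. Our method is different. It
also yields the following contrast to Krull's height theorem.

\begin{bthm} (Theorem \ref{random})
Let $G$ be as above and assume that $\Om(G)$ has no zero divisors.
Then the cokernel of almost every homomorphism
$\La(G)^{r+1}\to\La(G)^r$ is finite.
\end{bthm}

Both results rest on an inequality which is the main theorem of this
paper. Let $H$ be a uniform pro-$p$-group of dimension $d$ and
$H_s=H^{p^s}$. By a theorem of Harris (\cite{harris}, see also
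\cite{blls}), a non-zero element of $\Om(H)$ acts on $\fp[H/H_s]$ with
a cokernel of relative dimension $O(p^{-s})$. For applications one
needs other representations in place of $\fp[H/H_s]$, and several
families have been treated. Marshall \cite{marshall} and Hu \cite{hu}
dealt with certain permutation modules of products of copies of
$SL_2(\zp)$. In characteristic zero, algebraic representations were
treated by Fu \cite{fu} for the same groups (see also \cite{gs}) and
by Zehavi \cite{zehavi} for symplectic groups. We show that no
information on the representation is needed except the size of its
coinvariants. In the next two statements $H$ has simple Lie algebra
and is {\em standard} in the sense of Definition \ref{standard}, which
can always be achieved by passing to an open subgroup. The {\em order}
of an element of $\Om(H)$ is taken with respect to the powers of the
maximal ideal.

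\begin{bthm} (Theorem \ref{main})
Let $\delta^{-1}=20d(d+1)(d+2)$. There is a constant $C=C(H)$ such that
\[\dim V/aV\ \leq\ C\,e\,p^{-\delta s}\dim V+\dim V_{H_s}\]
for every non-zero $a\in\Om(H)$ of order $e$, every finite dimensional
$\Om(H)$-module $V$ and every $s\geq0$.
\end{bthm}

\begin{bthm} (Theorem \ref{harris})
Let $M$ be a finitely generated right $\Om(H)$-module and
$\eta=\delta/(d+\delta)$. Then, uniformly in $V$,
\[\dim M\otimes_{\Om(H)}V=\rk M\cdot\dim V+
O\big((\dim V)^{1-\eta}(\dim V_H)^{\eta}\big),\]
and the dimensions of the higher $\Tor$-groups are bounded by the same
error term.
\end{bthm}

In the text we prove versions for all semisimple Lie algebras, and for
reductive ones with one-dimensional centre such as $\mathfrak{gl}_n$.
There is no restriction on $p$. Our exponent is certainly not optimal,
and the papers just quoted give better ones in the cases to which they
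apply.

Applied to quotient rings, the inequality shows that the two-sided
ideal generated by an element of order $e$ has finite codimension,
bounded by a polynomial in $e$ (Corollary \ref{ideals}). This is a
quantitative answer to a question of Ardakov and Brown \cite{ab};
for earlier work on two-sided ideals see \cite{awz}, \cite{ardakov}
and \cite{aw}.

The proof is guided by the orbit method \cite{howe}. In characteristic
zero a smooth representation decomposes under the abelian group
$H_u/H_{2u}$, and is therefore induced from stabilizers of linear
forms on the Lie algebra. In characteristic $p$ the group ring of
$H_u/H_{2u}$ is local and there is no such decomposition. As a
substitute we construct in section \ref{seclattice} a lattice over
this ring whose fibres, on a suitable blow-up, are covered by induced
modules of comparable dimension. This reduces the theorem to the
permutation modules on coadjoint orbits, which are treated in section
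\ref{secorbit}.

\section{Basic properties of $\Om$-modules}

\subsection{Preliminaries}

Let $k$ be a field of characteristic $p$. From now on
$\Om(G)=k\kl G\kr$, and $I(G)$ is its augmentation ideal. A {\em
representation} is a smooth representation of finite dimension over
$k$, and $V_G$ denotes its coinvariants. For a right module $M$ we
abbreviate $M\otimes_{\Om(G)}V$ to $M\otimes_GV$. This is the quotient
of $M\otimes V$ by the span of the elements $xg\otimes v-x\otimes gv$.
Unadorned tensor products and dimensions are over $k$.

We use the following facts from \cite{la} and \cite{dsms}. If $G$ is
uniform of dimension $d$ with generators $g_1,\ldots,g_d$, then
$\Om(G)$ is a complete local Noetherian domain of finite global
dimension with maximal ideal $\M=I(G)$, and $\gr\Om(G)$ is the
polynomial ring in the symbols $x_j$ of the $g_j-1$. An element of
$\M^e\setminus\M^{e+1}$ has {\em order} $e$. Ranks are taken over the
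skew field of fractions.

For a $\zp$-lattice $T$ we write $[z]\in k\kl T\kr$ for the group
element belonging to $z\in T$. The order of $[z]-1$ is $p^j$ if
$z\in p^jT\setminus p^{j+1}T$. Hence, if $\gamma\in GL(T)$ is
congruent to $1$ modulo $p^j$ with $j\geq1$, then $\gamma$ acts
trivially on $\gr k\kl T\kr$, and $\gamma(f)-f$ has order at least
$p^j$ for every $f$.

\subsection{Standard groups}

\begin{defn}\label{standard}
A uniform group $H=\exp(L)\neq1$ is called {\em standard} if
$[L,L]\subseteq p^2L$ and $L=L_1\oplus\cdots\oplus L_t$ with ideals
$L_i$ such that each $L_i\otimes_{\zp}\qp$ is a simple Lie algebra.
\end{defn}

Every $p$-adic Lie group with non-zero semisimple Lie algebra has a
standard open subgroup. We fix a standard group $H$, let $d$ and $d_i$
be the ranks of $L$ and $L_i$, and put
\[H_s=\exp(p^sL),\qquad H^i_s=\exp(p^sL_i).\]
On $L$, and on its dual $L^*$, the operator $\exp(Y)-1$ is the action
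of $Y\in L$ followed by an automorphism of the lattice. In particular
$H_s$ acts trivially on both modulo $p^{s+2}$. We call
$\varphi\in L^*$ {\em primitive} if $\varphi(L_i)=\zp$ for all $i$,
and we put
\[S(\varphi,\sigma)=\{g\in H\mid g\varphi\equiv\varphi
\bmod p^\sigma L^*\}.\]

\subsection{The functions $h$ and $\nu$}

{\em Until the end of section \ref{seclattice} the field $k$ is
algebraically closed, $a\in\Om(H)$ is a non-zero element of order
$e\geq1$, and $M=\Om(H)/a\Om(H)$.} For a representation $V$ and an
open subgroup $U$ of $H$ let
\[h(V)=\dim V/aV=\dim M\otimes_HV,\qquad
\nu(U)=\frac{h(k[H/U])}{[H:U]}.\]

\begin{prop}\label{basic}
\begin{enumerate}
\item $h(V)\leq\dim V$, and $h(V/V')\leq h(V)\leq h(V')+h(V/V')$ for
every subrepresentation $V'$.
\item If $V$ is induced from $U$, then $h(V)\leq\nu(U)\dim V$. In
particular $\nu(U')\leq\nu(U)$ for $U'\subseteq U$.
\item {\rm(Harris)} $\nu(H_s)\leq e\,p^{-s}$.
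\end{enumerate}
\end{prop}

\begin{proof}
Assertion (i) is the right exactness of the tensor product. It implies
(ii), because a representation of $U$ has only trivial composition
factors. For (iii) put $q=p^s$. The graded ring of $k[H/H_s]$ is
$k[x_1,\ldots,x_d]/(x_1^q,\ldots,x_d^q)$. Its quotient by the symbol
of $a$ is spanned by the monomials not divisible by the leading
monomial $x^\alpha$ of this symbol. There are at most
$\sum_j\alpha_jq^{d-1}=eq^{d-1}$ of them.
\end{proof}

Induced modules will be produced by Lagrange interpolation, in the
following form.

\begin{lem}\label{lagrange}
Let $y_1,\ldots,y_n$ be elements of a valued field $(K,v)$ with
$v(y_b-y_{b'})<\kappa$ for $b\neq b'$. Assume that
$\sum_{b'\neq b}v(y_b-y_{b'})$ does not depend on $b$, and put
\[\ell_b(y)=\prod_{b'\neq b}\frac{y-y_{b'}}{y_b-y_{b'}}.\]
If $v(y-y_c)\geq\kappa$, then $v(\ell_c(y)-1)>0$, and $v(\ell_b(y))>0$
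for $b\neq c$.
\end{lem}

\begin{proof}
Each factor of $\ell_c(y)$ is congruent to $1$. Since
$v(y-y_{b'})=v(y_c-y_{b'})$ for $b'\neq c$, the assumption gives
$v(\ell_b(y))=v(y-y_c)-v(y-y_b)>0$ for $b\neq c$.
\end{proof}

\section{Coadjoint orbits}\label{secorbit}

The aim of this section is the following estimate.

\begin{prop}\label{orbit}
There is a constant $C=C(H)$ such that
\[\nu\big(S(\varphi,2(d+2)\rho)\big)\leq C\,e\,p^{-\rho}\]
for all primitive $\varphi\in L^*$ and all integers $\rho\geq1$.
\end{prop}

Semisimplicity enters through the next lemma.

\begin{lem}\label{tangent}
There is an integer $c\geq0$ with the following property. If $\varphi$
is primitive and $Y\in L$ satisfies
$Y(L\varphi)\subseteq p^{\rho+c}L^*$, then $Y\in p^\rho L$.
\end{lem}

\begin{proof}
We may treat each simple factor $\fg$ separately. By compactness it
suffices to show that $Y(\fg\varphi)\neq0$ whenever $Y$ and $\varphi$
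are non-zero. Using the Killing form, this says that
$\ad Y\circ\ad Y'\neq0$ for non-zero $Y,Y'\in\fg$. We regard $\fg$ as
a Lie algebra over its centroid and extend scalars to an algebraic
closure, so that $\fg$ stays simple. The pairs of lines with
$\ad Y\circ\ad Y'=0$ form a closed subset of
$\mathbb{P}(\fg)\times\mathbb{P}(\fg)$ which is stable under the
adjoint group. If it were not empty, it would contain a point fixed by
a Borel subgroup. The only such point is the pair of highest root
lines, but $(\ad e_\theta)^2e_{-\theta}\neq0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{orbit}]
Put $u=(d+2)\rho$, $q=p^u$, $S=S(\varphi,2u)$, $P=H_uS$ and
$T=L\varphi+qL^*$. Since $\exp(qY)\varphi\equiv\varphi+qY\varphi$
modulo $q^2$, we have $P\varphi+q^2L^*=\varphi+qT$. Hence $P$
preserves the lattice $T$, and $\tau(g)=(g\varphi-\varphi)/q$ lies in
$T$ for $g\in P$. Besides its action by automorphisms, $P$ has a
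second action on $R=k\kl T\kr$, given by
\[g*f=[\tau(g)]\,g(f).\]
With this action $k[P/S]\cong k[T/qL^*]$ is a quotient of $R$.

Let $v$ be the order function of $k\kl L^*\kr\supseteq R$. It is an
$H$-invariant valuation, and $v(g*f-f)>v(f)$ for $f\neq0$. Put
$R_j=\{f\in R\mid v(f)\geq j\}$ and $\beta(j)=\dim R/R_j$. Choose a
basis $z_1,\ldots,z_d$ of $L^*$ and divisors $q_i$ of $q$ such that
the $q_iz_i$ form a basis of $T$. With $X_i=[z_i]-1$ we have
$R=k\kl X_1^{q_1},\ldots,X_d^{q_d}\kr$ and
$k[P/S]=R/(X_1^q,\ldots,X_d^q)$. Therefore $k[P/S]$ is a quotient of
$R/R_{dq}$, and
\begin{equation}\label{beta}
\beta(3dq)\leq(3d)^d\,[P:S].
\end{equation}

Let $y=\sum_ic_i[q_iz_i]$, where the $c_i\in k$ are linearly
independent over $\fp$. Put $\kappa=p^{\rho+c}$ and
$P'=\{g\in P\mid v(g(y)-y)\geq\kappa\}$. The power series $[z]$ have
coefficients in $\fp$, so $P'$ is the group of those $g$ with
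$(g-1)T\subseteq\kappa L^*$. By Lemma \ref{tangent},
\[P\cap H_{\rho+c}\subseteq P'\subseteq H_\rho.\]
Let $g_1,\ldots,g_n$ represent $P/P'$; thus $n\leq\kappa^d$. As $v$ is
invariant, Lemma \ref{lagrange} applies to $y_b=g_b(y)$.

For $g\in P$ consider the vector
$w(g)=(1,g(y),\ldots,g(y)^{n-1})\in R^n$. Then
$w(g)=\sum_b\ell_b(g(y))\,w(g_b)$. Every $x\in R^n$ is uniquely of the
form $\sum f_b\,w(g_b)$ with $f_b$ in the field of fractions of $R$.
Let $F_j$ be the set of those $x\in R^n$ for which all $v(f_b)\geq j$.
The coefficients of the polynomials $\ell_b$ have valuation at least
$-\lambda$, where $\lambda=\kappa^{d+1}$. Hence
\[(R_{j+\lambda})^n\subseteq F_j\subseteq(R_j)^n.\]
Let $P$ act on each coordinate of $R^n$ by $*$. Then
$g*(f\,w(g_b))=(g*f)\,w(gg_b)$. By Lemma \ref{lagrange} the $F_j$ are
$P$-stable, and the vectors $f\,w(g_b)$ with $f\in R_j$ span a
submodule of $F_j/F_{j+1}$ isomorphic to
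$(R_j/R_{j+1})\otimes k[P/P']$, with trivial action on the first
factor. So $R^n/F_j$ has a filtration in which $\beta(j)$ of the
subquotients are copies of $k[P/P']$, while the others have total
dimension at most $n(\beta(j+\lambda)-\beta(j))$. For $j\geq dq$ this
module maps onto $k[P/S]^n$. We induce to $H$, apply Proposition
\ref{basic} and divide by $n[H:P]$ to obtain
\[\nu(S)[P:S]\leq\nu(P')\beta(j)+\beta(j+\lambda)-\beta(j).\]
If $\lambda\leq q$, we average over $dq\leq j<2dq$ and use
(\ref{beta}). This gives
\[\nu(S)\leq(3d)^d\big(\nu(H_\rho)+\lambda/q\big),\]
which holds trivially if $\lambda>q$. Finally
$\nu(H_\rho)\leq ep^{-\rho}$ and $\lambda/q=p^{c(d+1)}p^{-\rho}$.
\end{proof}

\section{Lattices of Taylor coefficients}\label{seclattice}

In this section we fix an integer $\sigma\geq1$ and put
\[\kappa=p^\sigma,\quad\Gamma=H/H_\sigma,\quad D=|\Gamma|=\kappa^d,
\quad\nu_\sigma=\max_{\varphi\ \mathrm{primitive}}
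\nu(S(\varphi,\sigma)).\]
Let $A_i=k\kl L_i\kr$ and $A=k\kl L\kr$ be the completed group
algebras of the {\em additive} groups, with maximal ideals $\m_i$ and
$\m$. The group $H$ acts on them by the adjoint action, and on free
modules coordinatewise. We call a submodule $E\subseteq A^n$ {\em
decomposed} if $n=n_1\cdots n_t$ and $E$ is the completed tensor
product of $H$-stable submodules $E_i\subseteq A_i^{n_i}$ of finite
codimension. In this case $E/\m E=\bigotimes_iE_i/\m_iE_i$.

\begin{thm}\label{lattice}
Put $u=5d(d+1)\sigma$. There are an integer $n\geq D$, a decomposed
submodule $N'\subseteq A^n$, a decomposed ideal $\fd$ and elements
$r_1,\ldots,r_m\in M\otimes N'$ such that, with $E=\fd N'$,
\begin{enumerate}
\item $m\leq2^d\nu_\sigma n+d+1$,
\item $E_i\supseteq\m_i^{p^u-1}A_i^{n_i}$ for all $i$,
\item $M\otimes_H(E/\m E)$ is spanned over $k$ by the images of the
$fr_j$ with $f\in\fd$ and $1\leq j\leq m$.
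\end{enumerate}
\end{thm}

The proof occupies the rest of the section.

\subsection{The construction}

Fix $i$, write $A_i=k\kl X\kr$ with $X=(X_1,\ldots,X_{d_i})$, and let
$\mathcal{P}_i$ be the space of polynomials over $k$ of degree less
than $D$ in $d_i$ variables. Its dimension $n_i$ satisfies
$D\leq n_i\leq D^{d_i}$. We identify $A_i^{n_i}$ with
$\Hom_k(\mathcal{P}_i,A_i)$. For $g\in H$ define elements
$\partial_g^\alpha$ of this module by the Taylor expansion
\[f(g(X)+W)=\sum_{|\alpha|<D}\partial^\alpha_g(f)\,W^\alpha,
\qquad f\in\mathcal{P}_i.\]
For each $g$ they form a basis. Put
\[N_{i,g}=\sum_\alpha\m_i^{\kappa|\alpha|}\partial_g^\alpha,\qquad
N_i=\sum_{g\in H}N_{i,g},\]
and let $\fa_i$ be the ideal generated by the determinants of all
$n_i$-tuples in $N_i$. Since the image of $N_i$ in $k^{n_i}$ is a
line, $\fa_i\subseteq\m_i$. We write $N_g$, $N$ and $\fa$ for the
completed tensor products over all $i$, and $n=\prod n_i$.

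\begin{lem}\label{taylor}
\begin{enumerate}
\item $\gamma N_g=N_{\gamma g}$ for $\gamma\in H$. In particular $N$
and $\fa$ are decomposed.
\item $H_\sigma$ acts trivially on $N/\m N$ and on $\fa/\m\fa$.
\item $N_i\supseteq\m_i^{\kappa D}A_i^{n_i}$,
$\fa_i\supseteq\m_i^{\kappa Dn_i}$ and $\dim N/\m N\leq D^{4d}$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\gamma\partial^\alpha_g=\partial^\alpha_{\gamma g}$, whence
(i). For $\gamma\in H_\sigma$ the entries of
$\varepsilon=\gamma g(X)-g(X)$ lie in $\m_i^{\kappa+1}$, and
\[\partial^\alpha_{\gamma g}=\sum_\beta\binom{\alpha+\beta}{\alpha}
\varepsilon^\beta\partial_g^{\alpha+\beta}.\]
As $\gamma$ acts trivially on $\gr A_i$, it follows that
$(\gamma-1)N_{i,g}\subseteq\m_iN_{i,g}$. This gives (ii), because the
determinant is multilinear. It also shows that $N_{i,g}$ depends only
on the image of $g$ in $\Gamma$. So $N_i$ has at most
$Dn_i(\kappa D)^{d_i}\leq D^{4d_i}$ generators. The inclusions in
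(iii) are clear.
\end{proof}

Thus $\Gamma$ acts on the graded ring and the graded module
\[B=\bigoplus_{j\geq0}\fa^j/\m\fa^j,\qquad
\N=\bigoplus_{j\geq0}\fa^jN/\m\fa^jN.\]
The projective scheme $\mathcal{Y}=\mathrm{Proj}\,B$ is the closed
fibre of the blow-up of $\mathrm{Spec}\,A$ along $\fa$, and
$\dim\mathcal{Y}\leq d-1$. We represent a closed point $x$ of
$\mathcal{Y}$ by a homomorphism $B\to k$, $f\mapsto f(x)$. The
stabilizer $H_x$ of the point fixes this homomorphism, since a
$p$-group has no non-trivial character with values in $k^\times$.

\subsection{The fibres}

Let $\R$ be the kernel of $B_1\otimes\N_0\to\N_1$. Evaluation at $x$
maps $\R$ onto a subspace $\R(x)$ of $\N_0$, and
\[F(x)=\N_0/\R(x)\]
is a representation of $H_x$.

\begin{prop}\label{fibre}
For every closed point $x$ of $\mathcal{Y}$,
\[h\big(\Ind_{H_x}^HF(x)\big)\leq2^d\,\nu_\sigma\,n\,[H:H_x].\]
\end{prop}

\begin{proof}
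{\em Step 1.} Choose $f_0\in\fa$ with $f_0(x)=1$. In the completed
local ring of the blow-up at $x$, the element $f_0$ generates $\fa$
and is neither a unit nor a zero divisor. This ring therefore has a
one-dimensional integral quotient in which $f_0\neq0$. Normalizing it,
we get a local homomorphism
\[\xi:A\to O=k\kl\varpi\kr\]
with $\theta=\xi(f_0)\neq0$ and $\xi(f)\equiv f(x)\theta\bmod
\varpi\theta$ for $f\in\fa$. Let $K$ be the field of fractions of $O$
and $v$ its valuation.

Let $\Theta_{i,g}$, $\Theta_i$ and $\Theta$ be the $O$-lattices
spanned by the images under $\xi$ of $N_{i,g}$, $N_i$ and $N$. The
surjection $\N_0\to\Theta/\varpi\Theta$ kills $\R(x)$, as one sees by
applying $\theta^{-1}\xi$ to a relation $\sum f_jw_j\in\m\fa N$. On
the other hand there are $n_i$-tuples in the $N_i$ whose determinants
have a product $\Delta$ with $\Delta(x)\neq0$. By Cramer's rule
$\Delta N\subseteq\sum_{j=1}^n\fa w_j$, where the $w_j$ are the tensor
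products of the members of these tuples. Hence $\dim F(x)\leq n$, and
so
\[F(x)=\Theta/\varpi\Theta=\bigotimes_i\Theta_i/\varpi\Theta_i.\]
Let $F_{i,g}$ be the image of $\Theta_{i,g}$ in
$\Theta_i/\varpi\Theta_i$. Then $F_g=\bigotimes_iF_{i,g}$ is the image
of $N_g$ in $F(x)$. These subspaces span $F(x)$, and
$\gamma F_g=F_{\gamma g}$ for $\gamma\in H_x$.

{\em Step 2.} Fix $i$ and let $\mu_i<\infty$ be the minimum of $v$ on
$\xi(\m_i)$. Consider the polydiscs
\[\mathcal{D}_g=\xi(g(X))+\varpi^{\kappa\mu_i}O^{d_i}.\]
The points $\xi(g(X))$ and $\xi(g'(X))$ are congruent modulo
$\varpi^j$ if and only if the homomorphisms $\xi g$ and $\xi g'$ are
congruent on $A_i$. So their distance is invariant under right
translation of $(g,g')$. It follows that
$U_i=\{g\mid\mathcal{D}_g=\mathcal{D}_1\}$ is a subgroup containing
$H_\sigma$, and that the distinct polydiscs are indexed by
$U_i\backslash H$. There are at most $D$ of them. As $k$ is infinite,
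some $k$-linear form in the coordinates preserves all distances
between distinct polydiscs. Lemma \ref{lagrange} applies to its
values. It provides polynomials $\ell_g$ over $K$ of degree less than
$D$ whose values lie in $1+\varpi O$ on $\mathcal{D}_g$ and in
$\varpi O$ on all the other polydiscs.

The dual lattice of $\Theta_{i,g}$ consists of those
$f\in\mathcal{P}_i\otimes K$ with $f(\mathcal{D}_g)\subseteq O$, again
because $k$ is infinite. So $\Theta_i^\vee$ consists of the $f$ which
are integral on all the polydiscs, and such an $f$ annihilates
$F_{i,g}$ if and only if $f(\mathcal{D}_g)\subseteq\varpi O$. Testing
against the $\ell_g\in\Theta_i^\vee$, we see that the spaces
$F_{i,g}$, $g\in U_i\backslash H$, are non-zero and pairwise distinct.

For each such $g$ choose elements of $\Theta_i^\vee$ which restrict to
a basis of the dual of $F_{i,g}$, and multiply them by $\ell_g$. All
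these products have degree less than $2D$. Their reductions, as
$k$-valued functions on the union of the polydiscs, are linearly
independent. Hence the products are linearly independent over $K$, and
\[\sum_{g\in U_i\backslash H}\dim F_{i,g}\leq
\binom{2D-1+d_i}{d_i}\leq2^{d_i}n_i.\]

{\em Step 3.} Let $U=\bigcap U_i$. By Step 2 we have $F_g=F_{g'}$ if
and only if $Ug=Ug'$. So $H_x$ permutes the summands of
$\bigoplus_{g\in U\backslash H}F_g$, and the stabilizer of each of
them is $H_x\cap U$. This direct sum is therefore induced from
$H_x\cap U$. It has dimension at most $2^dn$ and maps onto $F(x)$. By
Proposition \ref{basic},
\[h\big(\Ind_{H_x}^HF(x)\big)\leq2^d\,\nu(U)\,n\,[H:H_x].\]

{\em Step 4.} It remains to find a primitive $\varphi$ with
$U\subseteq S(\varphi,\sigma)$. The function
$\omega(z)=v(\xi([z])-1)$ on $L_i$ has minimum $\mu_i$ and satisfies
$\omega(pz)=p\,\omega(z)$. Hence the subgroup
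$L_i'=\{z\mid\omega(z)\geq\kappa\mu_i\}$ has a quotient $L_i/L_i'$ of
exponent exactly $p^\sigma$. Choose a surjection
$\varphi_i:L_i\to\zp$ with $\varphi_i(L_i')\subseteq p^\sigma\zp$. For
$g\in U$ we have $(g-1)L_i\subseteq L_i'$, so
$\varphi=\sum\varphi_i$ is as required.
\end{proof}

\subsection{The generators}

We now pass from the fibres to the whole module by the usual general
position argument.

\begin{proof}[Proof of Theorem \ref{lattice}]
Let $\bar M=k[\Gamma]/ak[\Gamma]$, regarded as a left $\Gamma$-module
by inversion. Then $M\otimes_HV=(\bar M\otimes V_{H_\sigma})_\Gamma$
for every representation $V$. Put
$m=\lceil2^d\nu_\sigma n\rceil+d$.

\medskip
{\em Claim:} There are $r_1,\ldots,r_m\in\bar M\otimes B_D\otimes\N_0$
such that, for every closed point $x$, the vectors $(\gamma r_j)(x)$
with $\gamma\in\Gamma$ span $\bar M\otimes F(x)$.
\medskip

Fix $x$ and let $\Gamma_x$ be its stabilizer, of index $l\leq D$.
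Forms of degree $D$ take arbitrary values at the $l$ points of the
orbit. Since $(\gamma r)(x)=\gamma(r(\gamma^{-1}x))$, the $ml$ vectors
$(\gamma r_j)(x)$, with $\gamma$ in a set of representatives of
$\Gamma_x\backslash\Gamma$, can be prescribed arbitrarily. By
Nakayama's lemma the condition at $x$ holds as soon as they span
$(\bar M\otimes F(x))_{\Gamma_x}$. By Proposition \ref{fibre} this
space has dimension at most $ml-d$. So the tuples $(r_j)$ which fail
at $x$ have codimension greater than $d$. The failing pairs
$(x,(r_j))$ form a closed set, since failure means that the
$(\gamma r_j)(x)$ and $\bar M\otimes\R(x)$ do not span
$\bar M\otimes\N_0$. As $\dim\mathcal{Y}<d$, the claim follows.

Let $w=\dim\bar M\otimes\N_0\leq D^{4d+1}$ and $b=wD$. The
$\gamma r_j$ and a basis of $\bar M\otimes B_{D-1}\R$ form the columns
of a matrix with $w$ rows and entries in $B_D$, which has rank $w$ at
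every point. The span of its maximal minors therefore contains $d$
elements $q_1,\ldots,q_d\in B_b$ without common zero on $\mathcal{Y}$.
Cramer's rule gives, inside $\bar M\otimes\N_b$,
\begin{equation}\label{cramer}
q_i(\bar M\otimes\N_0)\subseteq\sum_{j,\gamma}B_{b-D}\cdot\gamma r_j.
\end{equation}
Lift the $q_i$ to $I=\fa^b$ and let $\fq$ be the ideal they generate.
Since $B/(q_1,\ldots,q_d)$ is finite dimensional, Nakayama's lemma
shows that $I^{c+1}=\fq I^c$ for large $c$. By Proposition \ref{skoda}
of the Appendix there is a decomposed ideal $\fb$ with
\[I\fb=\fq\fb\quad\mbox{and}\quad\fb_i\supseteq\fa_i^{bd}.\]
Put $N'=\fa^DN$ and $\fd=\fa^{b-D}\fb$, and lift the images of the
$r_j$ in $\bar M\otimes\N_D$ to $M\otimes N'$. Then
$E=I\fb N=\fq\fb N$. Multiplying (\ref{cramer}) by $\fb$, we find that
$\bar M\otimes E/\m E$ is spanned by the elements $f\cdot\gamma r_j$
with $f\in\fd$ and $\gamma\in H$. In the coinvariants such an element
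equals $\gamma^{-1}(f)\,r_j$. This proves (iii).

Assertion (i) is clear. Finally $E_i$ contains $\fa_i^{(d+1)b}N_i$. By
Lemma \ref{taylor} it contains $\m_i^jA_i^{n_i}$ for
\[j=\kappa D\big((d+1)bn_i+1\big)<(d+2)D^{5d+4}\leq D^{5d+5}=p^u,\]
where we used $d\geq3$. This proves (ii).
\end{proof}

\section{The rank inequality}

\subsection{The main theorem}

Now $k$ is again any field of characteristic $p$. Let $G=H\times Z$,
where $H$ is standard and $Z$ is a uniform group, possibly trivial.
Put
\[J_s=I(H_s^1)\cdots I(H_s^t)\,\Om(G),\qquad
\delta=\frac1{20d(d+1)(d+2)}.\]
If $t=1$, then $V/J_sV=V_{H_s}$.

\begin{thm}\label{main}
There is a constant $C=C(H)$ with the following property. Let
$a\in\Om(G)$ be an element whose image in $\Om(H)$ is non-zero of
order $e$. Then
\[\dim V/aV\leq C\,e\,p^{-\delta s}\dim V+\dim V/J_sV\]
for every representation $V$ of $G$ and every $s\geq0$.
\end{thm}

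\begin{proof}
We may assume that $k$ is algebraically closed and that $e\geq1$. Put
$\rho=\lfloor\delta s\rfloor$. If $\rho=0$ the assertion holds for any
$C\geq p$. Otherwise we apply Theorem \ref{lattice} to the image of
$a$, with $\sigma=2(d+2)\rho$. Then $2u=\rho/\delta\leq s$, and by
Proposition \ref{orbit}
\begin{equation}\label{ratio}
m/n\leq C\,e\,p^{-\delta s}.
\end{equation}

Let $\tilde A_i=\Om(H_u^i)$, with maximal ideal $\tilde\m_i$. The map
$z\mapsto\exp(p^uz)$ induces an isomorphism
$L_i/p^uL_i\cong H^i_u/H^i_{2u}$, and hence an isomorphism of rings
\[A_i/\m_i^{p^u}\cong\tilde A_i/\tilde\m_i^{p^u}.\]
It is $G$-equivariant if $G$ acts on the right hand side by
conjugation. By Theorem \ref{lattice} (ii) the modules $\fd_i$,
$N'_i$, $E_i$ correspond to $G$-stable sub-bimodules $\tilde\fd_i$ of
$\tilde A_i$ and $\tilde N'_i$, $\tilde E_i$ of $\tilde A_i^{n_i}$.
Let $\tilde\fd\subseteq\Om(G)$ and
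$\tilde N',\tilde E\subseteq\Om(G)^n$ be their tensor products over
$k$. Then $\tilde N'\tilde\fd\subseteq\tilde E$. Moreover, again by
(ii), there is an equivariant surjection $\tilde E\to E/\m E$ with
kernel $\sum_i\tilde E\tilde\m_i$.

Let $\tilde M=\Om(G)/a\Om(G)$, so that
$\tilde M\otimes_G(E/\m E)=M\otimes_H(E/\m E)$. Lift the classes of
the $r_j$ modulo $\m N'$ to $\tilde r_j\in\tilde M\otimes\tilde N'$.
By Theorem \ref{lattice} (iii), $\tilde M\otimes\tilde E$ is spanned
by elements of the three kinds
\[\tilde r_jf,\qquad x\otimes wy,\qquad
xg\otimes w-x\otimes gwg^{-1},\]
where $f\in\tilde\fd$, $x\in\tilde M$, $w\in\tilde E$,
$y\in\tilde\m_i$ and $g\in G$. Consider the pairing
\[(\tilde M\otimes\Om(G)^n)\times V\to\tilde M\otimes_GV^n=(V/aV)^n,
\qquad\langle x\otimes w,v\rangle=x\otimes wv,\]
and the subspace $W=\sum_j\langle\tilde r_j,V\rangle$, which has
dimension at most $m\dim V$. Paired with $v$, the three kinds of
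elements give
\[\langle\tilde r_j,fv\rangle,\qquad\langle x\otimes w,yv\rangle,
\qquad\langle x\otimes gwg^{-1},(g-1)v\rangle.\]
Hence, for all $j\geq0$, the spans satisfy
\[\langle\tilde M\otimes\tilde E,\M^jV\rangle\subseteq
W+\langle\tilde M\otimes\tilde E,\M^{j+1}V\rangle.\]
As $\M$ acts nilpotently on $V$, we conclude that $W$ contains the
image of $\tilde M\otimes\tilde EV$. Now
$I(H^i_{2u})\subseteq\tilde\m_i^{p^u}$, so $\tilde EV$ contains
$(J_sV)^n$. Therefore
\[n\dim V/aV\leq m\dim V+n\dim V/J_sV,\]
and the theorem follows from (\ref{ratio}).
\end{proof}

\subsection{Harris' theorem with arbitrary coefficients}

Assume that $Z=1$ or $Z=\zp$. The second case covers, up to finite
index, $GL_n(\zp)$ and $GSp_{2n}(\zp)$. Put
\[\epsilon(V)=\inf_{s\geq0}\Big(p^{-\delta s}\dim V+
\sum_i\dim V_{H^i_s}\Big)+\dim V_Z,\]
where the last term is omitted if $Z=1$. Let $\eta=\delta/(d+\delta)$.

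\begin{thm}\label{harris}
Let $M$ be a finitely generated right $\Om(G)$-module. There is a
constant $C_M$ such that, for all representations $V$ and all $j\geq1$,
\[\big|\dim M\otimes_GV-\rk M\cdot\dim V\big|\leq C_M\,\epsilon(V),
\quad\dim\Tor_j^{\Om(G)}(M,V)\leq C_M\,\epsilon(V).\]
If $t=1$ and $Z=1$, then
$\epsilon(V)\leq(p+1)(\dim V)^{1-\eta}(\dim V_H)^\eta$.
\end{thm}

\begin{proof}
We have $I(H^1_s)V=\sum(g_j-1)V$ for $d_1$ generators $g_j$ of
$H^1_s$, and these commute with the other factors. Induction on $t$
gives $\dim V/J_sV\leq d^{t-1}\sum_i\dim V_{H_s^i}$. If $Z=\zp$, then
$\Om(G)=\Om(H)\kl z\kr$, and every non-zero element is a power of $z$
times an element to which Theorem \ref{main} applies. In both cases we
obtain $\dim V/aV=O(\epsilon(V))$ for each non-zero $a\in\Om(G)$.

The passage to matrices is routine. Let $\alpha$ be a matrix over
$\Om(G)$ with $l$ columns and of rank $r$. Clearing denominators, we
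find matrices $\alpha_1$, $\alpha_2$ and $a\neq0$ with
$\alpha_1\alpha\alpha_2=a\cdot1_r$. So the rank of $\alpha$ on $V^l$
is at least $r\dim V-O(\epsilon(V))$. The same bound for a matrix
$\alpha'$ of rank $l-r$ with $\alpha\alpha'=0$ gives the opposite
inequality. Now apply this to the differentials of a finite free
resolution of $M$.

For the last assertion note that $\dim V_{H_s}\leq p^{ds}\dim V_H$,
and take the largest $s$ with $p^{(d+\delta)s}\leq\dim V/\dim V_H$.
\end{proof}

The uniformity in $a$ has the following consequence in characteristic
zero. It applies to Artin representations as well as to algebraic ones.

\begin{cor}
Let $t=1$ and $Z=\zp^c$ with $c\geq0$, and let $M$ be a finitely
generated torsion right $\La(G)$-module. There is a non-zero
$f\in\La(Z)$ such that
\[\dim_K M\otimes_{\La(G)}W=O\big((\dim_K W)^{1-\eta}\big)\]
uniformly for all absolutely irreducible continuous representations
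$W$ of finite dimension, over finite extensions $K$ of $\qp$, on which
$f$ is not zero.
\end{cor}

\begin{proof}
We may assume $M=\La(G)/a\La(G)$ with $a\neq0$. Expand $a$ as a power
series in the $g_j-1$, for generators $g_j$ of $H$, with coefficients
in $\La(Z)$. Let $f$ be a non-zero coefficient. The ideal of all
coefficients is generated by those of degree at most $e$, for some
$e$. So $a$ acts on $W$ as a non-zero scalar multiple of an element of
$\mathcal{O}_K\kl H\kr$ whose reduction $\bar a$ is non-zero of order
at most $e$. Let $V$ be the reduction of a cyclic $H$-lattice in $W$.
Then $\dim V_H=1$ and $\dim_KW/aW\leq\dim V/\bar aV$. Apply Theorem
\ref{main} with $s$ chosen as in the last proof.
\end{proof}

\subsection{Two-sided ideals}

\begin{cor}\label{ideals}
Let $t=1$ and $\Om=\Om(H)$. There is a constant $C'=C'(H)$ such that,
for every non-zero $a$ of order $e\geq1$, the ideal $\Om a\Om$
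contains $\M^l$ for some $l\leq C'e^{1/\delta}\log(2e)$.
\end{cor}

\begin{proof}
Let $s$ be minimal with $Cep^{-\delta s}\leq1/2$, and put
$R=\Om/\Om a\Om$. By Theorem \ref{main} every representation $V$
killed by $a$ satisfies $\dim J_sV\leq\frac12\dim V$. Hence
$J_s^jV=0$ if $2^j>\dim V$. The module $V=R/J_s^{j+1}R$ has dimension
at most $p^{ds}(j+1)^d$, which is less than $2^j$ for some
$j=O(s+1)$. For this $j$ we get $J_s^jR=J_s^{j+1}R$, and so $J_s^jR=0$
by Nakayama's lemma. It remains to note that
$J_s\supseteq\M^{dp^s}$.
\end{proof}

\begin{rem}
The exponent must depend on the dimension. Let $H$ be the kernel of
$SL_n(\zp)\to SL_n(\mathbb{Z}/p^2)$ and $V$ the permutation module on
an $H$-orbit in $\mathbb{P}^{n-1}(\mathbb{Z}/p^{s+3})$. Since
$\dim\mathrm{End}(V)=O(p^{2s(n-1)})$, the annihilator of $V$ contains
an element of order $O(p^{2s/(n+1)})$. It does not contain
$\M^{p^s}$, because $H_s$ acts non-trivially. By the last proof,
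Theorem \ref{main} is false for this group with any exponent
$\delta>2/(n+1)$. We do not know the optimal value.
\end{rem}

\section{Modules up to finite modules}

{\em In this section $k$ is finite and all modules are finitely
generated.} They are compact and carry a Haar probability measure. As
in \cite{ven}, a module is called torsion if it is torsion over the
completed group algebra of an open uniform subgroup.

\subsection{The structure theorem}

\begin{thm}\label{structure}
Let $G$ be a compact $p$-adic Lie group with simple Lie algebra and
$M$ a torsion $\Om(G)$-module. The set of all $v\in M$ for which
$M/\Om(G)v$ is finite is open and has measure one.
\end{thm}

\begin{proof}
Let $H$ be a standard open subgroup, $\Om=\Om(H)$ and $\M=I(H)$. If
$\Om(G)v$ contains $\M^jM$, then by Nakayama's lemma so does
$\Om(G)v'$ for every $v'\in v+\M^{j'}M$, where $j'$ is so large that
$\Om(G)\M^{j'}M\subseteq\M^{j+1}M$. So the set is open. For the second
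assertion we may assume $G=H$.

Give $M$ the $\M$-adic filtration and its submodules the induced one.
For a graded submodule $Q$ of $\gr M$ the set
\[\Sigma_Q=\{v\in M\mid\gr(\Om v)=Q\}\]
is closed. There are only countably many $Q$, because $\gr M$ is
countable and Noetherian. It therefore suffices to show that $Q$ has
finite index whenever $\Sigma_Q$ has positive measure.

In that case $\Sigma_Q$ fills more than half of some coset of some
$\M^jM$, hence also of a coset of $\M^{j+1}M$ inside it, and so on. We
obtain $v\in\Sigma_Q$ such that, for all large $j$, more than half of
$v+\M^jM$ lies in $\Sigma_Q$. Put $\bar M=M/\Om v$. Choose a non-zero
$a\in\M$ with $av=0$, and elements $b_i\in\Om$ such that the symbols
of the $b_iv$ generate $Q$. Let $c$ bound the degrees of these
symbols.

Let $j>c$ be large, and let $w\in\M^jM$ be such that $v'=v+w$ lies in
$\Sigma_Q$. The $b_iv'$ have the same symbols as the $b_iv$, so their
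symbols generate $\gr(\Om v')$. By completeness,
\[\Om v'\cap\M^jM\subseteq\sum_i\M^{j-c}b_iv'\subseteq\M^{j-c}v'.\]
The element $aw=av'$ lies in the left hand side. Thus $aw=bv+bw$ for
some $b\in\M^{j-c}$, and the image of $aw$ in $\bar M$ lies in
$\M^{2j-c}\bar M$. The elements $w$ with this last property form a
closed subgroup of $\M^jM$ of relative measure greater than one half.
So they form all of $\M^jM$.

We have shown that $a$ annihilates $\M^j\bar M/\M^{2j-c}\bar M$ for
all large $j$. By Corollary \ref{ideals} there is an $l$, independent
of $j$, with $\M^{j+l}\bar M\subseteq\M^{2j-c}\bar M$. For $j>l+c$
Nakayama's lemma gives $\M^{j+l}\bar M=0$. Hence $\bar M$ is finite,
and so is $(\gr M)/Q$.
\end{proof}

The hypothesis of the next corollary holds if $G$ is a torsion-free
pro-$p$-group \cite{ab2}.

\begin{cor}\label{generators}
Let $G$ be as in the theorem and assume that $\Om=\Om(G)$ has no zero
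divisors.
\begin{enumerate}
\item In a module of rank $r$, almost every $(r+1)$-tuple generates a
submodule of finite index.
\item Every left ideal contains a left ideal of finite index which is
generated by two elements.
\item For every torsion module $M$ there are $a,b\in\Om$ and a
homomorphism $\Om/(\Om a+\Om b)\to M$ with finite kernel and cokernel.
\end{enumerate}
\end{cor}

\begin{proof}
In a module of positive rank the torsion submodule has infinite index,
and therefore measure zero. So almost every $r$-tuple leaves a torsion
quotient, and (i) follows from the theorem by Fubini. Assertion (ii)
is the case of rank one. For (iii) choose $v$ as in the theorem and
apply (ii) to its annihilator.
\end{proof}

\subsection{Modules over $\La(G)$}

From now on $k=\fp$.

\begin{cor}
\begin{enumerate}
\item Let $G=H\times Z$, where $H$ is standard with simple Lie algebra
and $Z$ is uniform. Let $M$ be a $\La(G)$-module and $r$ the
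$\Om(H)$-rank of $M_Z/p$. Then the quotient of $M$ by almost every
$(r+1)$-tuple is finitely generated over $\La(Z)$.
\item Let $G$ be a compact $p$-adic Lie group with simple Lie algebra
and $M$ a torsion $\La(G)$-module whose $\mu$-invariant over a
standard open subgroup vanishes. Then $M/\La(G)v$ is finitely
generated over $\zp$ for almost every $v\in M$.
\end{enumerate}
\end{cor}

\begin{proof}
For (i) apply Corollary \ref{generators} to $M_Z/p$ and use the
topological Nakayama lemma over $\La(Z)$. In (ii) the hypothesis
implies that $M/p$ is a torsion $\Om(G)$-module \cite[\S3.4]{ven}, and
we argue in the same way with Theorem \ref{structure}.
\end{proof}

Part (ii) applies to the quotient of any torsion module by its
$\zp$-torsion submodule, and so it complements the structure theorem
of \cite{ven} for that submodule. The trivial module $\zp^2$ shows
that the error need not be finite. For random presentations, which
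following \cite{fw} serve as models for class groups, it is finite.

\begin{thm}\label{random}
Let $G$ be a compact $p$-adic Lie group with simple Lie algebra such
that $\Om(G)$ has no zero divisors. Then the cokernel of almost every
homomorphism $\La(G)^{r+1}\to\La(G)^r$ is finite.
\end{thm}

\begin{proof}
By Corollary \ref{generators} the cokernel is almost surely finite
modulo $p$, hence finitely generated over $\zp$. If it is also
infinite, it has a non-zero homomorphism to an irreducible finite
dimensional continuous representation $W$ over $\qp$.

There are only countably many such $W$. Indeed, the Lie algebra has
countably many finite dimensional modules, each $W$ is the exponential
of one of them on some $H_s$, and $W$ is then a composition factor of
the induced representation.

For fixed $W$, a non-zero homomorphism forces the first $r$ relations
to define a singular endomorphism of $W^r$. Its determinant is a
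polynomial function on the lattice which is the image of
$M_r(\La(G))$ in $\mathrm{End}_{\qp}(W^r)$. This polynomial does not
vanish at the identity, so its zero set has measure zero.
\end{proof}

\begin{rem}
For $G=\zp^d$ such a cokernel, if it is not zero, has codimension at
most two. This agrees with the expectation that the corresponding
arithmetic modules are pseudo-null. For simple $G$ the same model
predicts far smaller modules. Of course the theorem makes no assertion
about any particular class group or Selmer group.
\end{rem}

\section{APPENDIX: Frobenius roots}

We prove the statement used in section \ref{seclattice}. It is a
simple case of Skoda's theorem for test ideals (\cite{ht},
\cite{bms}), and the argument is the usual one. We keep the notation
$A$, $A_i$ of that section.

\begin{prop}\label{skoda}
Let $I$ be a decomposed ideal of $A$, and let $\fq\subseteq I$ be an
ideal with $d$ generators such that $I^{c+1}=\fq I^c$ for some $c$.
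Then there is a decomposed ideal $\fb$ with $\fb_i\supseteq I_i^d$ and
$I\fb=\fq\fb$.
\end{prop}

\begin{proof}
Let $Q\geq c$ be a power of $p$. Every $f\in A$ is uniquely of the
form $\sum f_\alpha^QX^\alpha$ with $0\leq\alpha_j<Q$. For an ideal
$\mathfrak{c}$ let $\mathfrak{c}^{[Q]}$ be the ideal generated by the
$Q$-th powers of its elements. Let $\mathfrak{c}^{[1/Q]}$ be generated
by all $f_\alpha$, where $f$ runs through a set of generators of
$\mathfrak{c}$. This is the smallest ideal $\mathfrak{c}'$ with
$\mathfrak{c}\subseteq(\mathfrak{c}')^{[Q]}$. So its formation
commutes with automorphisms of $A$ and with products of ideals in
disjoint sets of variables, and
$(\mathfrak{c}_1^{[Q]}\mathfrak{c}_2)^{[1/Q]}=
\mathfrak{c}_1\mathfrak{c}_2^{[1/Q]}$.

Hence $\fb=(I^{dQ})^{[1/Q]}$ is decomposed and
$\fb_i\supseteq I_i^d$. Since $\fq$ has $d$ generators,
$\fq^j=\fq^{[Q]}\fq^{j-Q}$ for $j\geq dQ$. Therefore
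\[I^{[Q]}I^{dQ}\subseteq I^{(d+1)Q}=\fq^{(d+1)Q-c}I^c\subseteq
\fq^{[Q]}I^{dQ}.\]
Taking roots gives $I\fb\subseteq\fq\fb$. The other inclusion is
clear.
\end{proof}

\begin{thebibliography}{99}

\bibitem{amp}
C.~Albert, J.~Moser and M.~Philipp, \emph{Stafford's conjecture on
cyclicity of torsion modules}, arXiv:2611.24577 (2026).

\bibitem{ardakov}
K.~Ardakov, \emph{Prime ideals in nilpotent Iwasawa algebras}, Invent.
Math. \textbf{190} (2012), 439--503.

\bibitem{ab}
K.~Ardakov and K.~A. Brown, \emph{Ring-theoretic properties of Iwasawa
algebras: a survey}, Doc. Math., Extra Volume Coates (2006), 7--33.

\bibitem{ab2}
K.~Ardakov and K.~A. Brown, \emph{Primeness, semiprimeness and
localisation in Iwasawa algebras}, Trans. Amer. Math. Soc.
\textbf{359} (2007), 1499--1515.

\bibitem{aw}
K.~Ardakov and S.~Wadsley, \emph{Verma modules for Iwasawa algebras
are faithful}, M\"unster J. Math. \textbf{7} (2014), 5--26.

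\bibitem{awz}
K.~Ardakov, F.~Wei and J.~J. Zhang, \emph{Reflexive ideals in Iwasawa
algebras}, Adv. Math. \textbf{218} (2008), 865--901.

\bibitem{blls}
N.~Bergeron, P.~Linnell, W.~L\"uck and R.~Sauer, \emph{On the growth
of Betti numbers in $p$-adic analytic towers}, Groups Geom. Dyn.
\textbf{8} (2014), 311--329.

\bibitem{bms}
M.~Blickle, M.~Musta\c{t}\u{a} and K.~E. Smith, \emph{Discreteness and
rationality of $F$-thresholds}, Michigan Math. J. \textbf{57} (2008),
43--61.

\bibitem{css}
J.~Coates, P.~Schneider and R.~Sujatha, \emph{Modules over Iwasawa
algebras}, J. Inst. Math. Jussieu \textbf{2} (2003), 73--108.

\bibitem{cs}
J.~Coates and R.~Sujatha, \emph{Fine Selmer groups of elliptic curves
over $p$-adic Lie extensions}, Math. Ann. \textbf{331} (2005),
809--839.

\bibitem{dsms}
J.~D. Dixon, M.~P.~F. du~Sautoy, A.~Mann and D.~Segal, \emph{Analytic
pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

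\bibitem{fw}
E.~Friedman and L.~C. Washington, \emph{On the distribution of divisor
class groups of curves over a finite field}, Th\'eorie des nombres
(Qu\'ebec, 1987), de Gruyter, 1989, pp.~227--239.

\bibitem{fu}
W.~Fu, \emph{Sharp bounds for multiplicities of Bianchi modular
forms}, Ann. of Math. \textbf{200} (2024), 123--152.

\bibitem{gs}
L.~Guerrero S\'anchez and H.~Souza, \emph{Asymptotics of rational
representations for algebraic groups}, arXiv:2405.17360 (2024).

\bibitem{ht}
N.~Hara and S.~Takagi, \emph{On a generalization of test ideals},
Nagoya Math. J. \textbf{175} (2004), 59--74.

\bibitem{harris}
M.~Harris, \emph{$p$-adic representations arising from descent on
abelian varieties}, Compositio Math. \textbf{39} (1979), 177--245;
correction, ibid. \textbf{121} (2000), 105--108.

\bibitem{howe}
R.~Howe, \emph{Kirillov theory for compact $p$-adic groups}, Pacific
J. Math. \textbf{73} (1977), 365--381.

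\bibitem{hu}
Y.~Hu, \emph{Multiplicities of cohomological automorphic forms on
$GL_2$ and mod $p$ representations of $GL_2(\qp)$}, J. Eur. Math. Soc.
\textbf{23} (2021), 3625--3678.

\bibitem{la}
M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math.
I.H.E.S. \textbf{26} (1965), 389--603.

\bibitem{marshall}
S.~Marshall, \emph{Bounds for the multiplicities of cohomological
automorphic forms on $GL_2$}, Ann. of Math. \textbf{175} (2012),
1629--1651.

\bibitem{staff}
J.~T. Stafford, \emph{Module structure of Weyl algebras}, J. London
Math. Soc. \textbf{18} (1978), 429--442.

\bibitem{ven}
O.~Venjakob, \emph{On the structure theory of the Iwasawa algebra of a
$p$-adic Lie group}, J. Eur. Math. Soc. \textbf{4} (2002), 271--311.

\bibitem{zehavi}
S.~Zehavi, \emph{The Chabauty--Kim dimension inequality via
noncommutative Iwasawa theory}, arXiv:2611.18218 (2026).

\end{thebibliography}
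\end{document}
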